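\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1.}\ }
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sign}{sign}

\title[The product on Floer homology of mapping classes]
{The pair-of-pants product on Floer homology of mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

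\begin{abstract}
We compute the pair-of-pants product
$HF(\phi)\otimes HF(\psi)\to HF(\phi\psi)$, with integer coefficients, for
every pair of mapping classes of a closed oriented surface of genus at least
two. The answer is read off from the action of lifts on the circle at
infinity. Each homotopy class of sections contributes a cup product, a product
of degree zero components, or nothing, according to an Euler number. This
extends the formulas of Gautschi and Cotton-Clay for the module structure and
those of Yao and Zhao for iterated Dehn twists, and answers a question of
Cotton-Clay. As examples, we treat pseudo-Anosov and periodic classes, and find
multitwists for which classes supported on disjoint subsurfaces have nonzero
product.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the multiplicative structure of symplectic Floer
homology in dimension two. Let $\Sigma$ be a closed connected oriented surface
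of genus $\geq2$. Seidel \cite{S2} attached to each mapping class $\phi$ of
$\Sigma$ a $\Z_2$-graded Floer group, which we write cohomologically as
$HF^*(\phi)$. Over $\Z_2$, it was computed by Seidel \cite{S1} for products of
disjoint Dehn twists, by Gautschi \cite{G} for algebraically finite classes, by
Eftekhary \cite{E} for certain pseudo-Anosov classes, and by Cotton-Clay
\cite{CC} in general. Gautschi and Cotton-Clay also found the action of
$H^*(\Sigma;\Z_2)$.

That action is the case $\psi=\id$ of the pair-of-pants product
\[
HF^*(\phi)\otimes HF^*(\psi)\longrightarrow HF^*(\phi\psi).
\]
Cotton-Clay \cite[Section 1.5]{CC} asked for this product in general, and in
particular for the rings $\bigoplus_n HF^*(\phi^n)$. Yao and Zhao \cite{YZ}
computed it for iterates of a Dehn twist or a positive multitwist, under some
topological restrictions; see \cite{JYZ1} for applications and \cite{JYZ2} for
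higher dimensions. They list maps of finite type and twists along different
circles as open cases. We compute the product for all $\phi$ and $\psi$, over
$\Z$.

The answer is phrased in the language of Nielsen \cite{N}. Write
$\Sigma=\Hyp/\Pi$, where $\Hyp$ is the hyperbolic plane. We orient the circle
at infinity $S^1=\R/\Z$ \emph{clockwise} and set $T(\xi)=\xi+1$. For a finitely
generated subgroup $K\subset\Pi$ with limit set $\Lambda_K$, put
\[
\Omega_K=S^1\setminus\Lambda_K,\qquad S_K=\Hyp/K,\qquad
M_K=(\Hyp\cup\Omega_K)/K.
\]
Then $M_K$ is a compact surface with interior $S_K$; it is a disc if $K$ is
trivial. The lifts to $\Hyp$ of orientation preserving diffeomorphisms of
$\Sigma$ induce a group $\Gamma$ of homeomorphisms of $S^1$. It contains $\Pi$,
and $\Gamma/\Pi$ is the mapping class group. For $g\in\Gamma$, the centralizer
$\Pi_g$ of $g$ in $\Pi$ is finitely generated. Let $\tilde g:\R\to\R$ be the
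lift of $g$ with translation number in $[0,1)$, and set
\[
M_g=M_{\Pi_g},\qquad
N_g=\{\xi\in\Omega_{\Pi_g}:\tilde g(\xi)\leq\xi\},\qquad
\p_-M_g=N_g/\Pi_g .
\]
The set $\p_-M_g$ is a finite union of arcs and circles in $\p M_g$.

\begin{theorem}\label{thm:groups}
For every mapping class $\phi$ there is an isomorphism
\[
HF^*(\phi;\Z)\cong\bigoplus_{[g]}H^*(M_g,\p_-M_g;\Z),
\]
where $[g]$ runs over the $\Pi$-conjugacy classes of elements of $\Gamma$ lying
over $\phi$. Only finitely many summands are nonzero.
\end{theorem}

Over $\Z_2$ this is a reformulation of the results of \cite{G,CC}. We need it
because the particular isomorphism constructed here is compatible with
products. Through it, a class $a\in HF^*(\phi)$ has a component
$a(g)\in H^*(M_g,\p_-M_g)$ for each $g$ over $\phi$.

Since the groups are free, Poincar\'e duality makes the product equivalent to a
trilinear form $\la a_1,a_2,a_3\ra=\la a_1a_2,a_3\ra$, where
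$a_i\in HF^*(\phi_i)$ and $\phi_1\phi_2\phi_3=\id$. Suppose that
$g_1g_2g_3=\id$ in $\Gamma$. Define a group $K$ and an integer $m$ by
\[
K=\Pi_{g_1}\cap\Pi_{g_2}\cap\Pi_{g_3},\qquad
\tilde g_1\tilde g_2\tilde g_3=T^m .
\]
Thicken $\p_-M_{g_i}$ slightly to an open subset of $\p M_{g_i}$. Its preimage
in $S^1$ projects to an open set $U_i\subset\p M_K$, and $a_i(g_i)$ pulls back
to $H^*(S_K\cup U_i,U_i)=H^*(M_K,U_i)$. If $m=0$, the $U_i$ cover $\p M_K$, so
that the cup product of the three classes can be integrated over $M_K$. Let
$\bar a_i(g_i)\in\Z$ be the degree zero component of $a_i(g_i)$; it vanishes
unless $\p_-M_{g_i}$ is empty. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\phi_1\phi_2\phi_3=\id$ and $a_i\in HF^*(\phi_i;\Z)$. Then
\[
\la a_1,a_2,a_3\ra=
\sum_{m=0}\ \int_{M_K}a_1(g_1)\cup a_2(g_2)\cup a_3(g_3)
\;+\;\sum_{m=1}\bar a_1(g_1)\,\bar a_2(g_2)\,\bar a_3(g_3).
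\]
The sums run over the triples $(g_1,g_2,g_3)$ with $g_i$ over $\phi_i$,
$g_1g_2g_3=\id$ and the indicated value of $m$, up to simultaneous conjugation
by $\Pi$. Only finitely many terms are nonzero.
\end{theorem}

For a pseudo-Anosov class, every $\Pi_g$ is trivial. If $g$ has no fixed point,
its summand is $\Z$, with generator $e_g$ in degree $0$. Otherwise it is the
reduced cohomology $\tilde H^0(N_g)$, placed in degree $1$.

\begin{cor}\label{cor:pa}
Let $\phi,\psi$ and $\phi\psi$ be pseudo-Anosov. If $a$ and $b$ lie in the
summands of $g$ and $h$, then
$ab=\sum_{\gamma\in\Pi}a*(\gamma b\gamma^{-1})$, where $*$ is given as follows.
For $a,b$ of degree $1$,
\begin{align*}
e_g*e_h&=e_{gh}&&\text{if }\tilde g\tilde h<T,\\
e_g*b=b|N_{gh},\quad a*e_h&=a|N_{gh}
&&\text{if }\tilde g\tilde h\text{ has a fixed point},\\
a*b&=\Big(\int a\cup b\Big)e_{gh}&&\text{if }T^{-1}<\tilde g\tilde h<\id,
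\end{align*}
and $*$ is zero in all other cases.
\end{cor}

For any $\phi$, the even part of $HF^*(\phi)$ has a preferred basis. It consists
of the classes $1\in H^0(M_g)$ with $\p_-M_g=\emptyset$ and the orientation
classes in $H^2(M_g,\p M_g)$ with $\p_-M_g=\p M_g$.

\begin{cor}\label{cor:positive}
In this basis, all structure constants of the product of even classes are
nonnegative.
\end{cor}

By gluing, Theorem~\ref{thm:main} also determines the coproduct and the
operations given by $\Sigma$-bundles over other surfaces. We do not treat
chain-level structures, non-monotone maps or surfaces with boundary.

The computations in \cite{G,CC,YZ} confine holomorphic curves to the pieces of
a Nielsen--Thurston representative. This is not available for two unrelated
classes, and we make no use of such representatives. We work in the universal
cover, where hyperbolicity bounds the gradient of every solution. As a result,
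the counts survive large deformations of the boundary maps, and we deform until
they become Morse theory. The circle at infinity was used to study sections of
Lefschetz fibrations by Smith \cite{Sm}, and Floer equations with values in the
hyperbolic disc and holonomy in $PSL_2(\R)$ were studied by Seidel \cite{S3}.
Floer homology for a small slope which changes sign was computed by Drobnjak
and Uljarevi\'c \cite{DU}. Our reduction to Morse theory follows \cite{SZ,PSS}.

Section~\ref{se:floer} fixes conventions. Section~\ref{se:adm} introduces the
maps of $\Hyp$ that we deform, and Section~\ref{se:orbits} contains the
compactness results. Theorems~\ref{thm:groups} and~\ref{thm:main} are proved in
Sections~\ref{se:groups} and~\ref{se:product}. The corollaries and some
examples are in Section~\ref{se:examples}. Two lemmas on quasisymmetric maps
are proved in the appendix.

\section{Monotonicity and the product}\label{se:floer}

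Let $\omega$ be the hyperbolic area form. A symplectomorphism $\phi$ of
$\Sigma$ is {\bf monotone} if the closed form $\omega_\phi$ on its mapping
torus represents a multiple of the Euler class of the vertical tangent bundle
\cite{S2}. We define Hamiltonian vector fields by $\omega(X_F,\cdot)=dF$ and
write $\psi^F_t$ for the flow. As in \cite{G}, the Floer equation is
\begin{equation}\label{eq:floer}
u(s,t)=\phi(u(s,t+1)),\qquad \p_su+J_t(u)\big(\p_tu-X_{H_t}(u)\big)=0,
\end{equation}
and the differential leads from the limit at $s=-\infty$ to the limit at
$s=+\infty$. A small function then gives its Morse cochain complex, and its
flow turns clockwise around a minimum. Signs are defined by orientation lines,
with complex linear operators oriented by their complex structure. We use the
standard transversality, gluing and orientation theory
\cite{FH,FHS,MS} without further comment.

Let $P$ be a sphere with three cylindrical ends $(-\infty,0]\times S^1$; we call
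the complement of the ends the {\bf middle}. Monotone maps with
$\phi_1\phi_2\phi_3=\id$ define a flat bundle over $P$ whose sections satisfy
the periodicity condition in \eqref{eq:floer} for $\phi_i$ on the $i$-th end.
The form $\la\cdot,\cdot,\cdot\ra$ counts rigid sections solving
\begin{equation}\label{eq:pants}
(du-X_A)^{0,1}=0 .
\end{equation}
Here the fibrewise complex structure and the Hamiltonian-valued $1$-form $A$
are chosen so that \eqref{eq:pants} has the form \eqref{eq:floer} on the ends.
The duality pairing is $\la a,b\ra=\la a,b,1\ra$, with $1\in HF^0(\id)$.

Such representatives exist. Let $\alpha$ be a connection form on the bundle
$U\Sigma$ of oriented tangent lines with curvature proportional to $\omega$.
Then $\phi\mapsto[\phi^*\alpha-\alpha]\in H^1(U\Sigma;\R)=H^1(\Sigma;\R)$ is a
crossed homomorphism extending a nonzero multiple of the flux; compare
\cite{KM}. Its kernel is a subgroup which meets every mapping class and
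consists of monotone maps. Our proof applies to any choice of monotone
representatives with product $\id$.

A fixed point of $\phi$ lifts to a fixed point of a lift $f:\Hyp\to\Hyp$, and
$f$ is unique up to conjugation by $\Pi$. The Floer complex splits accordingly.
Likewise, a section over $P$ lifts to a section of the flat $\Hyp$-bundle given
by lifts with $f_1f_2f_3=\id$. The triple is unique up to simultaneous
conjugation, and the lifted section is then unique up to the common centralizer
$K$. We shall compute the contribution of each triple.

\section{Admissible maps}\label{se:adm}

In this section $G$ is a finitely generated subgroup of $\Pi$. A tensor on
$\Hyp$ is called {\bf bounded} if all its covariant derivatives, of every order
$\geq0$, are bounded. Let $\Dc_G$ be the group of orientation preserving
diffeomorphisms $f$ of $\Hyp$ which commute with $G$ and for which $df$ and
$df^{-1}$ are bounded. Such an $f$ is a quasi-isometry. Its boundary map $\p f$
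lies in the group $\Qc_G$ of orientation preserving quasisymmetric
homeomorphisms of $S^1$ commuting with $G$, all of which fix $\Lambda_G$
pointwise. A {\bf family} in $\Dc_G$ is a uniformly bounded,
$C^\infty_{\rm loc}$-continuous map from a compact parameter space. A family in
$\Qc_G$ is $C^0$-continuous and uniformly quasisymmetric. We write
$\delta_f(z)=d(z,f(z))$ for the displacement.

If $f\in\Dc_G$ preserves $\omega$, the action functional is defined on the
contractible space of paths with $y(t)=f(y(t+1))$. An element $\gamma\in G$
changes it by a constant. These constants form a class in $H^1(S_G;\R)$, the
flux of $f$, which is additive under composition. Let $\Sc_G\subset\Dc_G$ be
the group of area preserving maps with zero flux.

\begin{lemma}[Extension]\label{le:ext}
Let $q_\tau$ be a family in $\Qc_G$ parametrized by an interval or a square
$B$. A family $f_\tau$ in $\Sc_G$ with $\p f_\tau=q_\tau$, given over some of
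the faces of $B$, extends to such a family over $B$.
\end{lemma}

The proof is in Appendix~\ref{ap:qs}.

We use coordinates $(x,\rho)$ on the ends of $S_G$. On a funnel, $x$ is arc
length along the bounding geodesic and $\rho=\sinh r$, where $r$ is the
distance to it. If $G$ is trivial, $x$ is the angle about an origin and
$\rho=\cosh r$. In both cases $x$ increases clockwise and
$\omega=dx\wedge d\rho$. With $y=1/\rho$, the metric is equivalent to
$(dx^2+dy^2)/y^2$, with all derivatives, and $\p M_G=\{y=0\}$.

Let $q\in\Qc_G$ and choose a lift $\tilde q$ to $\R$ which fixes the points
over $\Lambda_G$. In the coordinate $x$, it gives for each boundary circle of
$M_G$ an increasing homeomorphism $x\mapsto q(x)$ of $\R$ with $q(x)-x$
periodic. These are quasisymmetric: the ratio of $q(x+y)-q(x)$ to $q(x)-q(x-y)$
is bounded above and below. Conversely, any such collection of maps defines an
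element of $\Qc_G$, with uniform constants. Indeed, it extends quasiconformally
over the funnels \cite{BA}, and by the identity over the convex core. Note that
quasisymmetry in the coordinate $x$ is a convex condition.

\begin{definition}
The map $q$, together with $\tilde q$, is {\bf admissible} if
$|\tilde q-\id|<1$, the equation $q(x)=x$ has finitely many solutions on
$\p M_G$, and at each solution $\xi$,
\begin{equation}\label{eq:quot}
\frac{q(x)-\xi}{x-\xi}\longrightarrow 0\text{ or }\infty
\qquad\text{as }x\to\xi.
\end{equation}
A family of such maps is admissible if the fixed points are given by finitely
many disjoint continuous functions of the parameter and the limits
\eqref{eq:quot} are uniform. A map or family in $\Sc_G$, with a lift $\tilde f$
of $\p f$, is admissible if its boundary values are. We put
$\p_-f=\{q(x)\leq x\}\subset\p M_G$.
\end{definition}

Along an admissible family, $\p_-f$ moves by an isotopy. The inverse of an
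admissible family is admissible. If two admissible families have the same
function $\sign(q(x)-x)$, the linear interpolation between them, in the
coordinate $x$, is admissible too.

\begin{lemma}[Displacement]\label{le:disp}
For an admissible family in $\Sc_G$, the function $\delta_f$ tends to infinity
in the ends of $S_G$, uniformly in the parameter. Conversely, if $f\in\Sc_G$
and $\delta_f\to\infty$ on $S_G$, then $f$ is admissible for the lift with
translation number in $[0,1)$.
\end{lemma}

\begin{proof}
A quasi-isometry maps the centre of an ideal triangle to within bounded
distance of the centre of the image triangle. So $f(x,y)$ is within bounded
distance of $(q(x),q(x+y)-q(x))$. Up to a change of constants,
$\delta_f(x,y)\leq C$ is therefore equivalent to
\begin{equation}\label{eq:disp}
|q(x)-x|\leq Cy,\qquad C^{-1}y\leq q(x+y)-q(x)\leq Cy .
\end{equation}
Suppose this holds for members $q_n$ of an admissible family at points
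$(x_n,y_n)$ with $y_n\to0$. Along a subsequence $x_n-\xi_n\to0$, where $\xi_n$
is fixed by $q_n$. By \eqref{eq:quot}, eventually
$|x_n-\xi_n|\leq2|q_n(x_n)-x_n|\leq2Cy_n$. Quasisymmetry then makes
$q_n(\xi_n+y_n)-\xi_n$ comparable to $y_n$, which contradicts \eqref{eq:quot}.

For the converse, let $\xi$ be a fixed point. The first inequality in
\eqref{eq:disp} holds at $(\xi,y)$. Hence, for every $C$, the second fails for
all small $y$. By continuity this gives \eqref{eq:quot} from the right, and by
quasisymmetry the same limit from the left. In particular the fixed points are
isolated.
\end{proof}

The next lemma is essentially due to Nielsen \cite{N}, apart from the statement
about flux.

\begin{lemma}[Lifts]\label{le:lifts}
Let $f$ be a lift of a monotone map and $g=\p f$. Then $\Pi_g$ is finitely
generated, and $f$ is an admissible element of $\Sc_{\Pi_g}$ for the lift
$\tilde g$. Let $f_1f_2f_3=\id$ be three such lifts, with $G_i=\Pi_{g_i}$, and
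with $K,m,U_i$ as in the introduction. Then $K$ is finitely generated,
$\max_i\delta_{f_i}\to\infty$ on $S_K$, and
$\Lambda_{G_i}\cap\Lambda_{G_j}=\Lambda_K$ for $i\neq j$. If $m\neq0$, then $K$
is trivial. If $m=0$, the $U_i$ cover $\p M_K$.
\end{lemma}

\begin{proof}
Suppose $\delta_f(z)\leq C$, and let $\gamma\in\Pi$ move $z$ into a fixed
compact fundamental domain. Then $\gamma f\gamma^{-1}$ belongs to a finite set
of lifts, and it determines the coset $\gamma\Pi_g$. So $\{\delta_f\leq C\}$ is
compact modulo $\Pi_g$. In the same way,
$\{\delta_{f_i},\delta_{f_j}\leq C\}$ is compact modulo $G_i\cap G_j=K$. A
quasi-isometry has bounded displacement on the convex hull of any set on which
it has bounded displacement. Hence $\Pi_g$ and $K$ act cocompactly on the convex
hull of an orbit, and are finitely generated. On a ray ending in
$\Lambda_{G_i}\cap\Lambda_{G_j}$ both displacements are bounded, so the ray ends
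in $\Lambda_K$.

The flux of $f$ on $\gamma\in\Pi_g$ is, up to sign, the integral of
$\omega_\phi$ over a torus in the mapping torus. The vertical unit tangent
bundle is isomorphic to the bundle of circles at infinity. Over the torus this
bundle is flat, with holonomy generated by $\gamma$ and $g$, which have a common
fixed point. So its Euler number is zero, and the flux vanishes by
monotonicity. Admissibility follows from Lemma~\ref{le:disp}.

If $K$ is nontrivial, all $\tilde g_i$ fix the points over $\Lambda_K$, so
$m=0$. Finally let $m=0$ and $\xi\in\Omega_K$. If $\tilde g_i(\xi)<\xi$ for
some $i$, then $\xi\in N_{g_i}$. Otherwise all three maps fix $\xi$. Since
$\xi$ lies in at most one $\Lambda_{G_i}$, it again lies in some $N_{g_i}$.
\end{proof}

\begin{lemma}[Pushing back]\label{le:push}
Every admissible $q\in\Qc_G$ is the initial member of an admissible family
$q_\tau$, $\tau\in[0,1]$, with $\tilde q_\tau<\tilde q$ over $\Omega_G$ for
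$\tau>0$.
\end{lemma}

This is also proved in Appendix~\ref{ap:qs}. We now describe the maps to which
everything will be deformed. A {\bf model function} for $G$ is a smooth
function $F$ on $S_G$ which equals $\rho V(x,y)$ in the ends, where $V$ is
smooth up to $y=0$ and nonzero on $y=0$, except near finitely many points
$(\xi,0)$. Near these we require
\[
V=\pm\mu(x)(x-\xi)\log\frac1{(x-\xi)^2+y^2},\qquad \mu>0\text{ smooth}.
\]
We regard $v=V(x,0)\p_x$ as a vector field on $S^1$, equal to zero on
$\Lambda_G$. For each admissible $q$ there is a model function with
$\sign v=\sign(q(x)-x)$. For an admissible family, it can be chosen to vary
continuously.

\begin{lemma}[Models]\label{le:model}
Let $F$ be a model function for $G$.
\begin{itemize}
\item[(i)] On compact time intervals, $\psi^F_t$ is a family in $\Sc_G$ with
boundary values $\exp(tv)$. For small $t>0$, bounded away from $0$, it is
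admissible, and $\p_-\psi^F_t=\{v\leq0\}$.
\item[(ii)] $|\nabla F|\to\infty$ on $S_G$, and for small $\e>0$ the fixed
points of $\psi^F_\e$ lie in a compact subset of $S_G$ independent of $\e$.
\item[(iii)] For large $c$, the set $\{F<-c\}$ is an open collar over
$\{v<0\}\subset\p M_G$.
\item[(iv)] In the unit disc model, $X_F$ and $(1-|z|^2)F$ extend continuously
to the closed disc. Their boundary values are $v$ and twice the angular
component of $v$.
\end{itemize}
\end{lemma}

\begin{proof}
In the ends $X_F=(V-yV_y)\p_x+yV_x\p_y$. This field is complete, since
$V_x=O(|\log y|)$. The components of the Lie derivative of $(dx^2+dy^2)/y^2$,
in an orthonormal frame, are linear combinations of $yV_{xy}$ and
$y(V_{xx}-V_{yy})$. Since $y^{j-1}\nabla^jV$ is bounded for every $j\geq2$, the
Lie derivative is a bounded tensor, and the flow is a family in $\Sc_G$. Near a
zero, $v$ is comparable to $\pm(x-\xi)\log|x-\xi|$, which gives
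\eqref{eq:quot}. This proves (i).

A bound on $|X_F(z)|$ persists along the flow line for bounded time, and so
bounds the displacement of $z$ under $\psi^F_t$. A fixed point of $\psi^F_\e$
is fixed by all $\psi^F_{k\e}$. So (ii) follows from (i) and
Lemma~\ref{le:disp}. For (iii), note that $\p_\rho F=V-yV_y$ has the same sign
as $v(x)$ when $y$ is small.

Statement (iv) is clear on $\Hyp\cup\Omega_G$. Under $\gamma\in G$, both
quantities are multiplied in absolute value by $|\gamma'|$. This factor tends
to zero as $\gamma\to\infty$, uniformly on a compact fundamental domain in
$\Hyp\cup\Omega_G$. So both extend by zero over $\Lambda_G$.
\end{proof}

\section{Connecting orbits}\label{se:orbits}

\begin{definition}
An {\bf admissible triple} over $K$ consists of admissible maps
$f_i\in\Sc_{G_i}$, where $K\subset G_1\cap G_2\cap G_3$ is finitely generated,
such that $f_1f_2f_3=\id$ and $\max_i\delta_{f_i}\to\infty$ on $S_K$. We define
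$m$ by $\tilde f_1\tilde f_2\tilde f_3=T^m$. In a family of admissible triples,
each $f_i$ is an admissible family and the divergence is uniform.
\end{definition}

We consider \eqref{eq:floer} for an admissible $f\in\Sc_G$, and
\eqref{eq:pants} for an admissible triple. The data $J,H,A$ are assumed to be
$G$-invariant on the cylinder, $G_i$-invariant on the $i$-th end of $P$, and
$K$-invariant on the middle. They are also assumed to be bounded in flat
trivializations over a fixed finite cover of the domain by discs and strips.
Distances are measured in these trivializations. Data lifted from $\Sigma$ are
of this kind.

\begin{lemma}[Gradient bound]\label{le:grad}
Every solution satisfies $|du|\leq C$, where $C$ depends only on the bounds for
the maps and the data.
\end{lemma}

\begin{proof}
Otherwise, rescale in the usual way at points where the gradient blows up, and
move their images to the origin by isometries. By boundedness, a subsequence
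converges to a nonconstant holomorphic map $\mathbb C\to(\Hyp,J)$, where $J$ has
bounded dilatation. But $(\Hyp,J)$ is quasiconformally, hence conformally,
equivalent to the disc. This contradicts Liouville's theorem.
\end{proof}

\begin{prop}[Connecting orbits]\label{prop:orbits}
Fix data with nondegenerate periodic orbits. Then all solutions have uniformly
bounded energy and diameter. Those on $P$ lie in a set which is compact modulo
$K$.
\end{prop}

\begin{proof}
By Lemma~\ref{le:grad}, the middle of a solution lies in a set
$\{\max_i\delta_{f_i}\leq C\}$, which is compact modulo $K$. On the cylinder,
and likewise on each end, the paths $u(s,\cdot)$ have bounded derivative. By
Lemma~\ref{le:disp} they lie in a set which is $C^0$-compact modulo $G$. The
action is $G$-invariant, so it is bounded on this set, and the energy $E$ is
bounded.

The periodic orbits are finite in number modulo $G$. Choose $C^0$-neighbourhoods
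of them of radius $r$ and at mutual distance at least $r$. By compactness there
is $\eta>0$ with $\|\p_su(s,\cdot)\|_{L^2}\geq\eta$ whenever $u(s,\cdot)$ is
outside these neighbourhoods. So $u$ is outside for time at most $E/\eta^2$,
and during this time it travels a distance at most $CE/\eta^2$. This bounds the
number of neighbourhoods it visits, and hence its diameter.
\end{proof}

For regular data, let $C^*(f)$ be the \emph{product} of the orientation lines
of the periodic orbits in $\Hyp$. By Proposition~\ref{prop:orbits} each
generator is connected to finitely many others, so the Floer differential is
defined. For $K\subset G$ set
\[
HF^*(f;K)=H^*\big(C^*(f)^K\big).
\]
Counting rigid solutions on $P$ modulo $K$ gives a trilinear form
$\la\cdot,\cdot,\cdot\ra_K$ on the groups $HF^*(f_i;K)$. The same estimates hold
for continuation equations with bounded data. Hence the groups and the form are
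independent of the data.

If $f$ is a lift of $\phi$, then $HF^*(f;\Pi_{\p f})$ is the corresponding
summand of $HF^*(\phi)$. The form on $\Sigma$ is the sum of the forms
$\la\cdot,\cdot,\cdot\ra_K$ over the conjugacy classes of triples of lifts. By
Lemma~\ref{le:grad}, only finitely many of these classes contain solutions.

The lift $\tilde f$ grades $C^*(f)$ over $\Z$. To see this, let $f$ act on the
space of pairs of distinct points of the closed disc, which is homotopy
equivalent to a circle. Comparing pairs on the boundary with pairs of nearby
points identifies the lifts of $\p f$ with the lifts of
$df:\Hyp\to GL^+_2(\R)$ to the universal cover, compatibly with composition.
Such a lift defines Conley--Zehnder indices. We normalize the degree to be the
Morse index for a small flow, lifted starting from the identity. Replacing
$\tilde f$ by $T\tilde f$ lowers degrees by $2$. The index formula therefore
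shows that the limits $x_i$ of a rigid solution on $P$ satisfy
\begin{equation}\label{eq:index}
\deg x_1+\deg x_2+\deg x_3=2-2m .
\end{equation}

\begin{prop}[Deformation]\label{prop:deform}
For an admissible family, the groups $HF^*(f_\tau;K)$ form a local system over
the parameter space, compatibly with passing to subgroups of $K$. For a family
of admissible triples, the trilinear form is parallel.
\end{prop}

\begin{proof}
Fix a bound for the data. By Lemmas~\ref{le:disp} and~\ref{le:grad} there are
sets $Y_i$, compact modulo $G_i$, and $Y$, compact modulo $K$, which contain the
ends and the middles of all solutions for all $\tau$. Let $\tau'$ be close to
$\tau$. On a large neighbourhood of these sets, $f_{i,\tau}^{-1}f_{i,\tau'}$ is
$C^\infty$-close to the identity. It has zero flux, so it is given there by a
small invariant generating function. On that neighbourhood, the equation for
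$\tau'$ is thus gauge equivalent to the equation for $\tau$ with a small
additional perturbation. Cut off this perturbation, $G_i$-invariantly on the
ends and $K$-invariantly on the middle. The result is a set of bounded data for
$\tau$ which has the same solutions as the equation for $\tau'$, since neither
equation has solutions leaving $Y_i$ and $Y$.

So the groups and the form for $\tau'$ are identified with those for $\tau$ by
ordinary continuation maps. Any two choices made here are joined by a homotopy
of small perturbations. The usual arguments therefore show that the
identifications do not depend on the choices, and that they compose correctly
for three nearby parameters.
\end{proof}

We also need to pass to limits in which the symmetry group jumps. Then new
generators may exist far away, and there is no isomorphism of Floer groups.

\begin{prop}[Limits]\label{prop:limit}
Use coefficients in $\Z/n$. Let $f_{i,\tau}$, $\tau\in[0,1]$, be families in
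$\Sc_K$ with $\max_i\delta_{f_{i,\tau}}\to\infty$ uniformly on $S_K$. Suppose
they form an admissible triple over $K$ for each single $\tau$, with groups
$G_i$ for $\tau=0$ and subgroups $G_i'\subset G_i$ for $\tau>0$. Let
$\tau_\nu\to0$, and choose uniformly bounded regular data converging in
$C^\infty_{\rm loc}$ to regular data for $\tau=0$. Then any $K$-invariant
cocycles $z_{i,\nu}\in C^*(f_{i,\tau_\nu})$ have a subsequence converging
coefficientwise to cocycles $z_i\in C^*(f_{i,0})^K$, and along it
\[
\la z_{1,\nu},z_{2,\nu},z_{3,\nu}\ra_K=\la z_1,z_2,z_3\ra_K
\qquad\text{for large }\nu.
\]
\end{prop}

\begin{proof}
On any compact set, the generators for large $\nu$ correspond to those for
$\tau=0$. Since $\Z/n$ is finite, a convergent subsequence exists.

The middles of all solutions lie in a fixed set $Y$, compact modulo $K$. Given
$D$, follow an end of a solution until it first leaves the $D$-neighbourhood of
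$Y$. For large $\nu$, the equation and the action on this neighbourhood are
arbitrarily close to those for $\tau=0$. The action for $\tau=0$ is bounded on
all paths with derivative at most $C$. So the energy of the piece under
consideration has a bound independent of $D$. By the second paragraph of the
proof of Proposition~\ref{prop:orbits}, so does its diameter. Taking $D$ large,
we see that for large $\nu$ all solutions stay in the $D$-neighbourhood of $Y$.
The same argument applies to cylinders ending at a given generator.

By compactness and regularity, the rigid solutions in question correspond
bijectively, with signs, to those for $\tau=0$ once $\nu$ is large. Hence the
$z_i$ are cocycles and the values of the form agree.
\end{proof}

If, for some $i$, the whole family $f_{i,\tau}$ is admissible for $G_i$, then
its complexes for large $\nu$ coincide with $C^*(f_{i,0})$, and this
identification is the one of Proposition~\ref{prop:deform}. In that case we may
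take $z_{i,\nu}$ independent of $\nu$.

\section{Floer homology of admissible maps}\label{se:groups}

We consider maps $f_\e=\psi^{F^1}_\e\cdots\psi^{F^k}_\e$ and put
$F=F^1+\dots+F^k$, in two cases. In the {\bf model case}, $k=1$ and $F$ is a
model function for $G$. In the {\bf positive case}, the $F^j$ are multiples of
model functions for groups containing $G$, and the sum of their boundary vector
fields is positive on $\Omega_G$.

\begin{lemma}[Small flows]\label{le:small}
In either case, assume that $F$ is a Morse function. For small $\e>0$ and
suitable data, $C^*(f_\e)$ is the Morse cochain complex of $F$ on $\Hyp$,
equivariantly for $G$. Along a path of such maps, the isomorphism of
Proposition~\ref{prop:deform} is the Morse continuation map.
\end{lemma}

\begin{proof}
In both cases $|\nabla F|\to\infty$ on $S_G$, the map $f_\e$ is admissible, and
its fixed points lie in a compact subset of $S_G$ independent of $\e$. In the
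model case this is Lemma~\ref{le:model}(i),(ii). In the positive case it follows
from Lemma~\ref{le:model}(iv), because $X_F$ extends continuously to $M_G$
without zeros on the boundary. There we also get $F\to+\infty$.

Fix a large compact set $Y\subset S_G$. On $Y$, the map $f_\e$ agrees with
$\psi^F_\e$ up to $O(\e^2)$. A compactly supported perturbation of this size
creates no orbits far from the critical points. After such a perturbation and a
gauge transformation, we may take the equation on $Y$ to be
\[
\p_su+J(u)\big(\p_tu-\e X_F(u)\big)=0,
\]
with $J$ independent of $t$ and $\nabla F$ Morse--Smale. For small $\e$ the
periodic orbits are the critical points.

\step{Claim} \emph{For each $C$ there is $D$, independent of $Y$, with the
following property. If $\e$ is small enough, depending on $Y$, and $u$ is a
solution of energy at most $C\e$, then every piece $u|[s_0,s_1]\times S^1$
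lying over $Y$ has diameter at most $D$.}

\smallskip
Small energy implies small gradient, so the loops $u(s,\cdot)$ are short. Choose
uniformly separated discs around the critical points in $\Hyp$. Outside
slightly smaller discs, $|\nabla F|$ has a positive lower bound. Averaging the
equation over $t$ in a small chart gives
$\|\p_su(s,\cdot)\|_{L^2}\geq\eta\e$ for loops outside the discs, with $\eta>0$
independent of $Y$. So the $L^2$-length of the part of $u$ outside the discs is
at most $C/\eta$. Since the loops are short, the claim follows.

A connecting orbit has energy $\e(F(x^+)-F(x^-))=O(\e)$. By the claim it lies
over $Y$, if $Y$ contains the $(D+1)$-neighbourhood of the critical points. We
are now in the situation of \cite[Theorem 7.3]{SZ}: for a Morse--Smale function
which is sufficiently $C^2$-small on a compact aspherical region, the solutions
in that region are independent of $t$ and regular. This identifies the
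complexes. The same argument applies to continuation equations whose
coefficients depend on $s$ but not on $t$, which gives the last statement.
\end{proof}

Let $f\in\Sc_G$ be admissible and $K\subset G$ finitely generated. As in the
introduction, a small open thickening of $\p_-f$ determines an open set
$U_f\subset\p M_K$.

\begin{prop}[Floer groups]\label{prop:groups}
There are canonical graded isomorphisms
\[
HF^*(f;K)\cong H^*(M_K,U_f),
\]
compatible with admissible families and with passing to subgroups of $K$. In the
positive case of Lemma~\ref{le:small}, the class $1$ is represented by the sum
of the local minima.
\end{prop}

\begin{proof}
Choose a Morse model function $F$ with $\sign v=\sign(\p f(x)-x)$. Interpolate
linearly between $\p f$ and $\exp(\e v)$. By Lemma~\ref{le:ext}, this lifts to
an admissible path from $f$ to $\psi^F_\e$. Proposition~\ref{prop:deform} and
Lemma~\ref{le:small} identify $HF^*(f;K)$ with the cohomology of the
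$K$-invariant Morse cochains. This is $H^*(S_K,\{F<-c\})$ for large $c$. By
Lemma~\ref{le:model}(iii), both this group and $H^*(M_K,U_f)$ are identified by
restriction with
\begin{equation}\label{eq:pair}
H^*\big(M_K,\{F<-c\}\cup\{v<0\}\big).
\end{equation}

Let $f_\tau$ be an admissible path, and suppose that such choices have been made
at its two ends. Join the two model functions by a path $F_\tau$ with the signs
prescribed by $f_\tau$. Linear interpolation gives an admissible square of
boundary maps. By Lemma~\ref{le:ext} it lifts to a square whose sides are
$f_\tau$, $\psi^{F_\tau}_\e$ and the two chosen paths. Along
$\psi^{F_\tau}_\e$, transport is Morse continuation, which is the identification
given by the isotopy of $\p_-f_\tau$. This proves compatibility with families.
For a constant path it proves independence of the choices. If $G$ is trivial,
the origin may be allowed to vary with $\tau$, so it does not matter either. In
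particular, the isomorphism is compatible with conjugation by $\Pi$.

In the positive case, choose a model function $F^0$ for $G$ with $v>0$, and
replace $(F^1,\dots,F^k)$ by $(\tau F^0,(1-\tau)F^1,\dots,(1-\tau)F^k)$. This
path stays in the positive case. Morse continuation along it preserves the sum
of the local minima.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
By Lemma~\ref{le:lifts}, Proposition~\ref{prop:groups} applies to each lift of
a monotone representative, with $K=G=\Pi_g$. Only finitely many conjugacy
classes of lifts have fixed points.
\end{proof}

\section{The product formula}\label{se:product}

We first treat triples in which one map is strictly positive at infinity.

\begin{prop}[Strict triples]\label{prop:strict}
Let $(f_1,f_2,f_3)$ be an admissible triple with $m=0$, $G_1=K=G_2\cap G_3$ and
$\tilde f_1>\id$ over $\Omega_K$. Then for $a_i\in HF^*(f_i;K)$,
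\[
\la1,a_2,a_3\ra_K=\int_{M_K}a_2\cup a_3 .
\]
\end{prop}

\begin{proof}
\step{Step 1} \emph{Reduction to small flows.} Put $q=\tilde f_2$ and
$r=\tilde f_3^{-1}$. All inequalities below are taken over $\Omega_K$, which is
compact modulo $K$. The hypothesis says that $q<r$, and also that $r<q+1$ if $K$
is trivial. We deform $q$ and $r$, equivariantly for $G_2$ and $G_3$
respectively, keeping these inequalities and keeping the signs of $q-\id$ and
$r-\id$.

Choose model functions $F_i$ for $G_i$, $i=2,3$, whose boundary fields $v_i$
have the sign of $\tilde f_i-\id$. Since $q<r$, the sets $\{v_2<0\}$ and
$\{v_3<0\}$ cover $\p M_K$. Multiply $F_i$, in the ends, by a positive function
of $x$ which equals $1$ on $\{v_i\leq0\}$ and makes the positive part of $v_i$
uniformly small. In this way we achieve
\[
v_2+v_3<0\quad\text{on }\p M_K .
\]
Let $q''=\exp(\e v_2)$ and $r''=\exp(-\e v_3)$. Then $q''<r''$. If $\e$ is small
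we also have $q''<\max(r,\id)$. Indeed, $r-\id$ has a positive lower bound on
$\{q\geq\id\}$, and $q''<\id$ elsewhere.

Next choose a diffeomorphism $\theta$ of $\p M_{G_3}$, supported in
$\{r<\id\}$, which there satisfies $\id\leq\theta<r^{-1}$ and is uniformly close
to $r^{-1}$. Then $r'=r\theta$ is admissible with the same signs as $r$. It
satisfies $r\leq r'\leq\max(r,\id)$, and it can be taken so close to
$\max(r,\id)$ that $q''<r'$. Now interpolate linearly along
\[
(q,r)\longrightarrow(q,r')\longrightarrow(q'',r')\longrightarrow(q'',r'').
\]
Only one entry moves at a time, and it stays pointwise between its initial and
final values. So the first entry stays below the second. If $K$ is trivial, then
$\max(r,\id)-\min(q,\id)<1$, and for small $\e$ the upper inequality persists as
well.

By Lemma~\ref{le:ext}, lift these paths to paths from $f_i$ to $\psi^{F_i}_\e$
for $i=2,3$, and let $f_1=(f_2f_3)^{-1}$ follow along. This is a family of
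admissible triples, and both sides of the formula are constant along it. We may
therefore assume that $f_i=\psi^{F_i}_\e$ for $i=2,3$, with $\e$ as small as we
please.

\step{Step 2} \emph{Confinement.} Put $F_1=-F_2-F_3$. The map $f_1$ belongs to
the positive case of Lemma~\ref{le:small}. After a generic change of $F_2,F_3$
and of the complex structures $J_i$ on the three ends, all $F_i$ are
Morse--Smale and their ascending manifolds are mutually transverse. Let $c$
bound the absolute values of all their critical values. Note that $F_1$ has
finitely many critical points in $S_K$.

Fix a large compact set $Y\subset S_K$. Choose closed $1$-forms $\beta_2,\beta_3$
on $P$, where $\beta_i$ equals $dt$ on the $i$-th end, $-dt$ on the first end,
and $0$ on the remaining end. Put $\beta_1=0$ and
\[
A=\e(F_1\beta_1+F_2\beta_2+F_3\beta_3).
\]
On the $i$-th end $A=\e F_i\,dt$. Over $Y$, this connection on the trivial
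bundle has curvature $O(\e^2)$ and holonomies $f_i$ up to $O(\e^2)$. So after a
gauge transformation and a compactly supported perturbation of size $O(\e^2)$,
our equation over $Y$ is \eqref{eq:pants} for this $A$.

Deform each $\beta_i$ linearly to a form $\chi(s)\,dt$ supported on the $i$-th
end, with $\chi=1$ for $s\ll0$. Then translate the cut-off functions towards
$s=-\infty$, creating three long necks on which $A=0$. Throughout, the three
integrals $\int d\beta_i$ are equal, and the integrals $\int|d\beta_i|$ are
bounded.

Let $u$ be a solution over $Y$ of any of these equations, with limits $x_i$. Its
energy is $-\e\sum_iF_i(x_i)$ plus the curvature term, which is
$\pm\e\sum_i\int F_i(u)\,d\beta_i+O(\e^2)$. In particular the energy is $O(\e)$.
Hence $u$ has small diameter on the union of the middle, the necks and the
cut-off regions; for the necks see \cite[Lemma 4.7.3]{MS}. Since
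$\sum_iF_i=0$, the curvature term is in fact $o(\e)$. So the energy is at most
$(3c+1)\e$ for small $\e$.

Apply the claim in the proof of Lemma~\ref{le:small} to the first end, and then
to the other two. It shows that $u$ stays within a distance $D'$ of the critical
set of $F_1$, where $D'$ does not depend on $Y$. We choose $Y$ to contain the
$(D'+1)$-neighbourhood of this set. Then no solution over $Y$ reaches $\p Y$.
Moreover, every solution of the original equation lies over $Y$. Its energy
obeys the same bound, because the bundle is flat up to $O(\e^2)$, and the same
argument applies up to the first point at which it would leave $Y$.

\step{Step 3} \emph{Degeneration.} By Step 2, the solutions over $Y$ form
moduli spaces which are compact up to breaking, and they give a chain homotopy
as in \cite{PSS}. When the necks become infinitely long, a solution splits into
a sphere, which is constant, and three planes. The $i$-th plane solves
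$\p_su+J_i(\p_tu-\e\chi(s)X_{F_i})=0$. As in Lemma~\ref{le:small}, it is regular
and independent of $t$, so it is an upward gradient half-line starting at $x_i$.
The triple intersections of ascending manifolds give such configurations, and
they lie over $Y$ by the same estimate.

Hence $\la z_1,z_2,z_3\ra_K$ is the intersection number in $S_K$ of the three
locally finite cycles made from the ascending manifolds of the cocycles $z_i$.
For $z_1=1$ the first cycle is the fundamental class. The other two are
Poincar\'e dual to $a_2$ and $a_3$, viewed in the groups \eqref{eq:pair}. Since
$\{v_2<0\}$ and $\{v_3<0\}$ cover $\p M_K$, their intersection number is
$\int_{M_K}a_2\cup a_3$.
\end{proof}

To remove strictness, we must know that the class $1$ does not escape to
infinity in a limit.

\begin{lemma}[Units]\label{le:unit}
Use coefficients in $\Z/n$. Let $f_\tau$, $\tau\in[0,1]$, be a family in $\Sc_K$
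with $\id\leq\tilde f_\tau<T$. Suppose that $f_0$ is admissible for a group
$G\supset K$, that $f_\tau$ is admissible for $K$ when $\tau>0$, and that
$\p_-f_\tau=\emptyset$ for all $\tau$. Let $z$ be a limit, as in
Proposition~\ref{prop:limit}, of cocycles representing
$1\in HF^0(f_{\tau_\nu};K)$. Then $z$ represents $1\in HF^0(f_0;K)$.
\end{lemma}

\begin{proof}
We have $[z]=\lambda\cdot1$ with $\lambda\in\Z/n$. Let $h$ be a clockwise
rotation, so small that $\tilde h\tilde f_\tau<T$ for all $\tau$. Put
$k_\tau=(hf_\tau)^{-1}$, with the lift $(\tilde h\tilde f_\tau)^{-1}$. Then
$k_\tau$ is an admissible family for the trivial group, and $\p_-k_\tau=S^1$.
Let $o\in HF^2(k_\tau;\{1\})$ be the orientation class.

For every $\tau$, including $\tau=0$, Proposition~\ref{prop:strict} applies to
the triple $(h,f_\tau,k_\tau)$ over the trivial group. It gives
$\la1,1,o\ra=1$. By Proposition~\ref{prop:limit} we conclude that
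$1=\la1,z,o\ra=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{le:lifts}, each triple of lifts with $f_1f_2f_3=\id$ is admissible
over its common centralizer $K$. Write $a_i$ for the class of $a_i(g_i)$ in
$HF^*(f_i;K)$, and assume that $a_i(g_i)$ is homogeneous. We show that
$\la a_1,a_2,a_3\ra_K$ equals the corresponding term of the formula. Both are
integers, so it suffices to prove this modulo every $n$.

\step{Case $m=0$} By \eqref{eq:index} we may assume that the degrees add up to
$2$. One of them is then zero. Both sides are cyclically symmetric in the graded
sense, so we may assume that $a_1=1$ and $\p_-f_1=\emptyset$. In particular
$\tilde f_1\geq\id$.

Apply Lemmas~\ref{le:push} and~\ref{le:ext} to $f_2$ and $f_3$. This gives
admissible families $f_{i,\tau}\in\Sc_{G_i}$, $i=2,3$, and we put
$f_{1,\tau}=(f_{2,\tau}f_{3,\tau})^{-1}$. For $\tau>0$ we have
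$\tilde f_{2,\tau}\tilde f_{3,\tau}\leq\tilde f_2\tilde f_3$, with equality only
over $\Lambda_{G_2}\cap\Lambda_{G_3}=\Lambda_K$. Hence
$\tilde f_{1,\tau}>\tilde f_1\geq\id$ over $\Omega_K$. For small $\tau$ we also
have $\tilde f_{1,\tau}<T$. So for small $\tau>0$,
Proposition~\ref{prop:strict} gives
\[
\la1,a_2,a_3\ra_K=\int_{M_K}a_2\cup a_3
\]
for the deformed triple. The right-hand side does not depend on $\tau$, because
$\p_-f_{i,\tau}$ stays inside the chosen thickening of $\p_-f_i$ for $i=2,3$.

By Lemma~\ref{le:disp}, a bound on $\delta_{f_{i,\tau}}$ confines a point to a
set which is compact modulo $G_i$, and so bounds $\delta_{f_i}$, for $i=2,3$.
Hence $\max_i\delta_{f_{i,\tau}}\to\infty$ uniformly on $S_K$.
Proposition~\ref{prop:limit} and Lemma~\ref{le:unit} now give the formula for
$\tau=0$.

\step{Case $m=1$} Here $K$ is trivial. By \eqref{eq:index} we may assume that
all three classes equal $1$, so that $\id\leq\tilde f_i<T$. We must show that
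$\la1,1,1\ra=1$. Consider the maps
\[
p_0=\id\ \leq\ p_1=\tilde f_3\ \leq\ p_2=\tilde f_2\tilde f_3\ \leq\ p_3=T,
\]
and put $p_{j,\tau}(\xi)=(1-\tau)p_j(\xi)+\tau(\xi+j/3)$. For $\tau>0$ the three
inequalities are strict. By Lemma~\ref{le:ext} there are families $f_{i,\tau}$
with product $\id$ and
\[
\tilde f_{3,\tau}=p_{1,\tau},\qquad
\tilde f_{2,\tau}=p_{2,\tau}\,p_{1,\tau}^{-1},\qquad
\tilde f_{1,\tau}=T\,p_{2,\tau}^{-1},
\]
which start at $f_i$ and end at the clockwise rotation by $2\pi/3$ about the
origin. For $\tau>0$ we have $\id<\tilde f_{i,\tau}<T$, so these are admissible
for the trivial group. For no $\tau\in[0,1]$ do the three boundary maps have a
common fixed point, since the product of their lifts is $T$. Hence
$\max_i\delta_{f_{i,\tau}}\to\infty$ uniformly. By
Propositions~\ref{prop:deform} and~\ref{prop:limit} and Lemma~\ref{le:unit}, it
is enough to consider $\tau=1$.

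There we use the standard complex structure and no perturbation. Each rotation
has the origin as its only fixed point. Every solution has energy zero, so the
constant section is the only one. Its linearized operator is complex linear and
has index zero. An element of the kernel again has energy zero, so it is
parallel and hence vanishes. The section is therefore regular. The class $1$ is
the origin with its complex orientation, as one sees by deforming through
rotations to a small one. So the section counts as $+1$.

\step{Other values of $m$} Again $K$ is trivial. No $N_{g_i}$ is the whole
circle, because $\tilde g_i$ has translation number $\geq0$ and
$\tilde g_i-\id$ changes sign at each fixed point outside $\Lambda_{G_i}$. So
$HF^*(f_i;\{1\})$ is concentrated in degrees $0$ and $1$. The sum of the three
degrees lies between $0$ and $3$, and \eqref{eq:index} cannot hold.
\end{proof}

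\section{Examples}\label{se:examples}

We first record the duality pairing. The class $1\in HF^0(\id)$ lies in the
summand of $g=\id$, so the summand of $g$ pairs only with that of $g^{-1}$. If
$g$ has a fixed point, the triple $(g,g^{-1},\id)$ has $m=0$, and the pairing is
Lefschetz duality on $M_g$. If it has none, then $M_g$ is a disc, $m=1$, and
$\la e_g,e_{g^{-1}}\ra=1$.

\begin{proof}[Proof of Corollary~\ref{cor:pa}]
Since the centralizers are trivial, the pairs of conjugates of $g$ and $h$, up
to simultaneous conjugation, are indexed by $\gamma\in\Pi$. Put $k=(gh)^{-1}$.
We have $m=1$ with all three classes of degree zero exactly when $g$ and $h$
have no fixed points and $\tilde g\tilde h<T$. This gives the first line. If
$m=0$, the degrees are $0,1,1$ in some order. When the class of degree zero
belongs to $g$ or $h$, the condition $m=0$ says that $\tilde g\tilde h$ has a
fixed point, and duality gives the second line. When it belongs to $k$, the
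condition reads $T^{-1}<\tilde g\tilde h<\id$, which gives the third.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:positive}]
The pairing is a permutation matrix in the preferred bases, so it suffices to
evaluate the trilinear form on basis elements. A term with $m=1$ is $0$ or $1$.
A nonzero term with $m=0$ involves two classes $1$ and an orientation class, say
that of $M_{g_3}$. Then $U_3=\p M_K$, so $M_K\to M_{g_3}$ is a finite covering,
and the term is its degree.
\end{proof}

\noindent(Finite type) Let $\phi$ be of finite type in the sense of \cite{G},
and let $\Sigma_0$ be the union of the pieces on which it is the identity. By
\cite[Section 3]{G}, a nonempty fixed point class is a component of $\Sigma_0$
or a single point of index $1$. In the first case $M_g$ is that component, and
$\p_-M_g$ is the part of its boundary outside Gautschi's $\p_+\Sigma_0$. In the
second case the summand is $\Z$. Lefschetz duality turns
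Theorem~\ref{thm:groups} into the formula of \cite[Theorem 1]{G}, and
Theorem~\ref{thm:main} with $\phi_1=\id$ gives the module structure stated
there.

\smallskip\noindent(Periodic classes) Let $\phi_1,\phi_2,\phi_3$ be nontrivial
isometries with product $\id$. The summand of a hyperbolic lift is the
cohomology of an annulus relative to one boundary circle, so it vanishes. Thus
$HF^*(\phi_i)$ is generated by the fixed points. Let $x_i$ be a fixed point with
clockwise rotation angle $2\pi\theta_i$, where $0<\theta_i<1$. Three rotations
of $\Hyp$ through these angles with product $\id$ either have a common centre,
or are centred at the vertices of a triangle. The triangle has angles
$\pi\theta_i$ if $m=1$ and $\pi(1-\theta_i)$ if $m=2$. Therefore
$\la x_1,x_2,x_3\ra$ vanishes if $\theta_1+\theta_2+\theta_3>1$. Otherwise it is
the number of $\Pi$-orbits of triples of lifts with product $\id$ centred over
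$x_1,x_2,x_3$.

\smallskip\noindent(Pseudo-Anosov classes) Suppose $\phi$ fixes a singularity
with $p$ prongs and turns it clockwise by one prong. A lift $g$ fixing this
point has translation number $1/p$. By Corollaries~\ref{cor:pa}
and~\ref{cor:positive}, the class $e_{g^{i+j}}$ occurs in $e_{g^i}e_{g^j}$ with
positive coefficient whenever $i,j>0$ and $i+j<p$. In particular
$e_g^{\,p-1}\neq0$.

\smallskip\noindent(Multitwists) The product need not respect a common
reducing system. Let $Q\subset\Sigma$ be a pair of pants whose complement has
three components $A_1,A_2,A_3$ of positive genus. Fix a lift $\tilde Q$. Choose
boundary generators $\gamma_i$ of its stabilizer, with
$\gamma_1\gamma_2\gamma_3=1$, such that $\gamma_i$ moves the arc of $S^1$ on the
side of $\tilde Q$ clockwise. This is possible after renumbering. Let $\tau_i$
be the Dehn twist along $\p A_i$, and $t_i$ its lift which is the identity on
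$\tilde Q$. We choose the common handedness of the twists so that $\gamma_it_i$
is the identity on the adjacent lift $\tilde A_i$. With indices modulo $3$, put
\[
\phi_i=\tau_i\tau_{i+1}^{-1},\qquad g_i=\gamma_i\,t_i\,t_{i+1}^{-1}.
\]
The $t_i$ commute with each other and with the $\gamma_j$, so $g_1g_2g_3=\id$.
The map $g_i$ is the identity on $\tilde A_i$. It moves the arc on the side of
$\tilde Q$ clockwise, because the $t_j$ fix the limit set of $\tilde Q$
pointwise. By equivariance, $M_{g_i}\cong A_i$ and $\p_-M_{g_i}=\emptyset$. The
lifts $\tilde g_i$ are $\geq\id$, are not the identity, and have fixed points,
so $m=1$. By Theorem~\ref{thm:main} and Corollary~\ref{cor:positive},
\[
\la1_{A_1},1_{A_2},1_{A_3}\ra>0 .
\]
So $1_{A_1}\in HF^0(\phi_1)$ and $1_{A_2}\in HF^0(\phi_2)$ have nonzero product,
although $A_1$ and $A_2$ are disjoint. This contrasts with the absence of
crossing curves for the iterates of one twist \cite{YZ}.

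\appendix

\section{Quasisymmetric maps}\label{ap:qs}

\begin{proof}[Proof of Lemma~\ref{le:ext}]
\step{Step 1} \emph{Extension in $\Dc_G$.} Douady and Earle \cite{DE} extend
each orientation preserving homeomorphism $q$ of $S^1$ to a diffeomorphism
$E(q)$ of $\Hyp$. The map $E$ commutes with composition by isometries on either
side, and is continuous from the uniform topology to $C^\infty_{\rm loc}$.
Normalized quasisymmetric maps with a given constant form a compact set. Moving
any point and its image to the origin, we see that $E$ takes families in $\Qc_G$
to families in $\Dc_G$.

It remains to contract the group of $b\in\Dc_G$ with $\p b=\id$, in a way that
preserves families. We follow \cite{EM}. Let $w_t$ be a quasiconformal
homeomorphism of $\Hyp$ whose Beltrami coefficient is $t$ times that of $b$, and
put $b_t=E(\p w_t)^{-1}w_t$. By naturality of $E$, this does not depend on the
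normalization of $w_t$, commutes with $G$, and has boundary value $\id$. We have
$b_0=\id$ and $b_1=b$. Elliptic regularity and the compactness of normalized
quasiconformal maps show, as above, that families go to families. Thus
$E(q_\tau)^{-1}f_\tau$ extends over $B$, and so does $f_\tau$, as a family in
$\Dc_G$.

\step{Step 2} \emph{A retraction $\Dc_G\to\Sc_G$.} Every bounded $2$-form on
$S_G$, with integral zero if $S_G$ is closed, has a bounded primitive which
depends on it linearly and is continuous in families. In the closed case, use
Hodge theory. Otherwise, write the form as $h\,dx\wedge d\rho$ in the ends and
take $-(\int_{\rho_0}^\rho h\,d\rho)\,dx$ there. This is bounded because $|dx|$
is comparable to $1/\rho$. What remains is a compactly supported form. It has a
primitive which, outside a compact set, is a multiple of $dx$ in one end.

Apply Moser's argument to $f^*\omega-\omega$ with this primitive. It makes $f$
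area preserving by composing it with the flow of a bounded vector field. Then
remove the flux by composing with the flow of a bounded closed $1$-form, chosen
linearly in its cohomology class. Bounded vector fields do not change boundary
values, and both corrections are trivial on $\Sc_G$. Applying them to the family
from Step 1 proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:push}]
We work in the coordinate $x$ and with small $\tau$. Choose a smooth probability
density $\chi$ supported in $(0,1)$, and put
\[
u_\tau(x)=\int q(x-\tau s)\chi(s)\,ds .
\]
For $\tau>0$ this is a diffeomorphism with $q(x-\tau)<u_\tau(x)<q(x)$. By
convexity the $u_\tau$ are uniformly quasisymmetric.

A fixed point of $u_\tau$ is close to a fixed point of $q$, say $0$. The
inequalities $q(x-\tau)<x<q(x)$ and \eqref{eq:quot} place it in
$[-2\tau,2\tau]$. Let $x'$ lie in this interval and let $x\neq x'$. The measure
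$dq$ is doubling, so
\[
\frac{u_\tau(x)-u_\tau(x')}{x-x'}
\quad\text{is comparable to}\quad
\frac{q(\ell)}{\ell},\qquad \ell=\tau+|x-x'| .
\]
Hence $u_\tau$ has exactly one fixed point $\xi(\tau)$ near $0$, which depends
continuously on $\tau$. Moreover, the quotient \eqref{eq:quot} for $u_\tau$ at
$\xi(\tau)$ tends to the same limit as for $q$ when both $\tau$ and
$x-\xi(\tau)$ tend to $0$.

It remains to correct the derivative at $\xi(\tau)$ for $\tau>0$. Let
$\theta_\tau$ be the identity, except near each such fixed point, where
\[
\theta_\tau\big(\xi(\tau)+\eta t\big)=\xi(\tau)+\eta\,\sign(t)\,|t|^\kappa,
\qquad|t|\leq1 .
\]
Here $\kappa=2$ if the limit in \eqref{eq:quot} is $0$, and $\kappa=1/2$ if it
is $\infty$. We choose $\eta=\eta(\tau)\in(0,\tau)$ continuous and so small that
$q_\tau=u_\tau\theta_\tau$ still satisfies $q_\tau<q$. The maps $q_\tau$ are
uniformly quasisymmetric, tend to $q$, and have the same fixed points as
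$u_\tau$. Their quotient \eqref{eq:quot} is the product of those of $u_\tau$ and
$\theta_\tau$. The first factor gives the required limit uniformly for $\tau$
near $0$, where the second can only help. The second factor gives it for $\tau$
bounded away from $0$. So the family is admissible.
\end{proof}

\end{document}
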